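\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{construction}[subsection]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Prism}{\mathbf{\Delta}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\dlog}{\mathrm{dlog}\,}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
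\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title[Nearby cycles of log regular schemes]{Replete diagonals and the $p$-adic nearby cycles \\ of log regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the logarithmic syntomic complexes of any log regular scheme of mixed characteristic in terms of $p$-adic nearby cycles, integrally and in all weights. If the log structure contains the special fiber, then along that fiber the complex of weight $i$ is the truncation of the nearby cycles in degrees at most $i$. It follows that the sheaves of $p$-adic vanishing cycles of such a scheme are generated by symbols. These results extend theorems of Tsuji, Colmez--Nizio\l{} and Bhatt--Mathew, and of Bloch--Kato, Hyodo and Saito--Sato. The proof uses repletions of diagonals to reduce statements about log syntomic cohomology to statements about the log cotangent complex.
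\end{abstract}

\maketitle

\section{Introduction}
Fix a prime $p$. Syntomic cohomology is assembled from differential forms, and it approximates the $p$-adic \'etale cohomology of the generic fiber. The approximation is imperfect already for $\Spec(\Z_p)$. In degree and weight one it is the inclusion
\[\Z_p^\times/p \to \mathbb{Q}_p^\times/p,\]
which misses the class of $p$. That class appears once the differential forms are allowed a logarithmic pole along the special fiber. One therefore expects that, for a scheme which is nonsingular in the logarithmic sense, logarithmic syntomic cohomology of weight $i$ computes \'etale cohomology exactly in degrees up to $i$. We prove this for all log regular schemes.

\subsection{Earlier comparison theorems} The first results of this kind concern the syntomic complexes of Fontaine--Messing and Kato, for families over a discrete valuation ring. In weights $i \le p-2$, the comparison is due to Kato and Kurihara \cite{Kat87, Kur87} in the smooth case, and to Tsuji \cite{Tsu00} in the log smooth case. Colmez--Nizio\l{} \cite{CN17} treat semistable families in all weights, up to a bounded power of $p$.

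The complexes $\Z/p^n(i)$ of Bhatt--Morrow--Scholze \cite{BMS19} and Bhatt--Lurie \cite{BL22} make integral statements possible in all weights. Such statements are proved over the integers of a complete algebraically closed field in \cite{BMS19} for smooth schemes and in \cite{CDN21} for semistable ones. For regular schemes without log structure there is the following theorem \cite[Theorem 1.8]{BM23}.

\begin{theorem}[Bhatt--Mathew]\label{thm:bm} Let $X$ be a $p$-torsion-free regular scheme, and let $j \colon X[1/p] \to X$ be the inclusion. The map $\Z/p^n(i)_X \to Rj_*\mu_{p^n}^{\otimes i}$ is an isomorphism on cohomology sheaves in degrees below $i$. In degree $i$ it is injective, and its image is generated by symbols of units of $X$.
\end{theorem}

\subsection{Logarithmic syntomic cohomology} Let $X = (X, \mathcal{M})$ be a $p$-torsion-free log regular log scheme in the sense of Kato \cite{Kat94}. Write $\iota \colon Y \to X$ for the fiber over $p$, write $X_{\rm triv}$ for the locus where the log structure is trivial, and let $j \colon U = X_{\rm triv}[1/p] \to X$ be the inclusion. We call $X$ \emph{vertical} if $p$ is invertible on $X_{\rm triv}$. This allows the log structure to have horizontal components as well.

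Let $\sqrt{X} \to X$ be the limit of the root stacks of order $p^m$ \cite{TV18}. We define the \emph{log syntomic complex} $\Z/p^n(i)_X$ as the pushforward to $X_{\et}$ of the syntomic complex of $\sqrt{X}$. After $p$-completion this is the theory which Binda--Lundemo--Park--{\O}stv{\ae}r \cite{BLPO23b} extract from logarithmic ${\rm THH}$; see Remark \ref{rem:logthh}. Since $U$ is open in $\sqrt{X}$, restriction gives a map
\[\alpha \colon \Z/p^n(i)_X \to Rj_*\mu_{p^n}^{\otimes i}.\]
Local sections $x_1, \dots, x_i$ of $\mathcal{M}^{\gp}$ are units on $U$. The cup product of their Kummer classes is the \emph{symbol} $\{x_1, \dots, x_i\}$, a local section of $R^ij_*\mu_{p^n}^{\otimes i}$.

\begin{theorem}\label{mainthm} Let $X$ be a $p$-torsion-free log regular log scheme, and let $i \ge 0$ and $n \ge 1$.
\begin{enumerate}
\item The map $\alpha$ is an equivalence away from $Y$, and its cofiber is concentrated in degrees $\ge i$.
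\item The complex $\iota^*\Z/p^n(i)_X$ is concentrated in degrees $\le i$. The map $\alpha$ identifies its $i$th cohomology sheaf with the subsheaf of $\iota^*R^ij_*\mu_{p^n}^{\otimes i}$ generated by symbols.
\item If $X$ is vertical, then the cofiber of $\alpha$ is concentrated in degrees $\ge i+1$, and $\alpha$ induces an equivalence
\[\iota^*\Z/p^n(i)_X \xrightarrow{\simeq} \iota^*\tau^{\le i}Rj_*\mu_{p^n}^{\otimes i}.\]
\end{enumerate}
\end{theorem}

No base ring is involved, the underlying scheme may be singular, and there is no condition on $p$, on the residue fields, or on the multiplicities of the components of $Y$. For the trivial log structure, parts (1) and (2) are Theorem \ref{thm:bm}. The example of $\Z_p$ shows that (3) fails without verticality. In the vertical case, taking global sections gives
\[H^q(X, \Z/p^n(i)_X) \cong H^q_{\et}(U, \mu_{p^n}^{\otimes i}) \quad \text{for all } q \le i.\]

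\subsection{Vanishing cycles and symbols} Parts (2) and (3) together yield a statement in which syntomic cohomology does not appear.

\begin{corollary}\label{cor:symbols} Let $X$ be a vertical $p$-torsion-free log regular log scheme. For all $i \ge 0$ and $n \ge 1$, the symbol map
\[\iota^*(\mathcal{M}^{\gp})^{\otimes i} \to \iota^*R^ij_*\mu_{p^n}^{\otimes i}\]
is a surjection of \'etale sheaves. \qed
\end{corollary}

This was proved by Bloch--Kato \cite{BK86} for smooth families over a discrete valuation ring, by Hyodo \cite{Hyo88} for semistable families, and by Saito--Sato \cite{SS20} for log smooth ones. To our knowledge, neither it nor Theorem \ref{mainthm} was known for log regular schemes in general. The corollary applies, for instance, to every regular scheme whose reduced special fiber is a normal crossings divisor, however wild the multiplicities are. We use the theorem of Bloch and Kato as an input, and we do not determine the kernel of the symbol map.

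\subsection{The role of the replete diagonal} Our starting point is an idea of Lundemo \cite{Lun21}, which builds on work of Rognes \cite{Rog09} and Kato--Saito \cite{KS04}. For a map of monoids $M \to M'$, the repletion of $M' \oplus_M M' \to M'$ splits as $M' \oplus M'^{\gp}/M^{\gp}$. Logarithmic invariants can be read off from the ordinary ring obtained by base change along this repletion. In \cite{Lun21}, a base-change formula for log ${\rm THH}$ is then proved by climbing a tower whose layers depend only on the log cotangent complex.

We apply this to $M \to M[1/p]$ and all its higher diagonals, and we take the Nygaard filtration as the tower. Modulo $p$, only finitely many layers matter. Descent along these diagonals is the saturated descent of Binda--Lundemo--Merici--Park \cite{BLMP23}, inspired by Nizio\l{} \cite{Niz08}; it is applied to $K(1)$-local log ${\rm TC}$ in \cite{BLMP24}. We use it to vary the monoid in two ways. Resolving $M$ by free monoids gives the upper bound and the symbols in part (2). Subdividing the cone of $M$ reduces the lower bounds to regular rings.

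The extra degree in part (3) needs a further argument. By refining the proof of Theorem \ref{thm:bm}, we show that the first nonzero cohomology group of the cofiber is detected at the generic points of the special fiber. There it is killed by any extension whose ramification index is divisible by $p$, and a vertical root stack supplies such extensions.

\subsection{Outline} Section \ref{sec:syn} collects the facts about syntomic complexes that we cite. In Section \ref{sec:replete} we set up the replete \v{C}ech nerve, and in Section \ref{sec:symbols} we use it to study residues and symbols. Section \ref{sec:regular} treats regular rings without log structure. Section \ref{sec:comparison} contains the proof of Theorem \ref{mainthm}.

\section{Syntomic complexes}\label{sec:syn}

\subsection{Conventions} We grade complexes cohomologically. Tensor products, exterior powers and quotients such as $B/t$ are derived, and $\LL_B$ is the cotangent complex over $\Z$. Monoids are discrete and commutative. For an abelian group $G$, we write $D(G) = \Spec \Z[G]$. A ring $B$ is \emph{$p$-quasisyntomic} if it has bounded $p$-power torsion and $\LL_B \otimes_B B/pB$ has Tor-amplitude in $[-1,0]$.

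\subsection{Recollections} We take the following from the literature.

\begin{enumerate}
\item[(S1)] The functors $\Z/p^n(i)$ on rings are multiplicative fpqc sheaves that commute with filtered colimits. They agree with $R\Gamma_{\et}(-, \mu_{p^n}^{\otimes i})$ on $\Z[1/p]$-algebras, and $\Z/p^n(1)$ is the flat cohomology of $\mu_{p^n}$. On $p$-quasisyntomic rings they take values in $\cD^{\ge -1}$. See \cite[\S 8.4]{BL22} and \cite[\S\S 1.1, 2.1]{BM23}.

\item[(S2)] Write $\Prism\{i\}$, $\cN^{\ge r}\Prism\{i\}$, $\cN^r$ and $\overline{\Prism}\{i\}$ for the reductions \emph{modulo $p$} of twisted absolute prismatic cohomology, its Nygaard filtration, the graded pieces of that filtration, and Hodge--Tate cohomology. The $B/p$-module $\cN^r(B)$ has a natural finite filtration whose graded pieces are shifts of modules $\wedge^a\LL_B/p$ \cite[Remark 5.5.8]{BL22}. The functor
\[\Fp(i)^\wedge = \fib(\varphi_i - \can \colon \cN^{\ge i}\Prism\{i\} \to \Prism\{i\})\]
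is defined on animated rings. It commutes with sifted colimits, vanishes for $i<0$, is unchanged by Nygaard completion, and satisfies the projective bundle formula \cite[\S\S 7.4, 9.1]{BL22}. If $B$ is a ring with $p$-henselization $B^h$, then $\Fp(i)(B) \to \Fp(i)^\wedge(B)$ is a base change of the map $R\Gamma_{\et}(B[1/p], \mu_p^{\otimes i}) \to R\Gamma_{\et}(B^h[1/p], \mu_p^{\otimes i})$.

\item[(S3)] There is a class $v_1 \in H^0(\Fp(p-1)(\Z))$, invertible over $\Z[1/p]$, such that
\[\colim_k \Fp(i + k(p-1))(B) \simeq R\Gamma_{\et}(B[1/p], \mu_p^{\otimes i})\]
for every ring $B$, where the transition maps are multiplication by $v_1$ \cite[Theorem 8.5.1]{BL22}, \cite[\S 1.2]{BM23}.

\item[(S4)] On $p$-torsion-free quasiregular semiperfectoid rings, the prismatic complexes in (S2) are discrete and the $\cN^{\ge r}\Prism\{i\}$ are subgroups of $\Prism\{i\}$. Their values on $p$-torsion-free $p$-quasisyntomic rings are obtained from these by descent. If $I$ is the prismatic ideal, then $\varphi_i(\cN^{\ge r}\Prism\{i\}) \subset I^{r-i}\Prism\{i\}$. Multiplication by $v_1$ maps $\Prism\{i\}$ isomorphically onto $I\Prism\{i+p-1\}$ and raises the Nygaard filtration by $p$. The induced map $\theta \colon \cN^r \to \cN^{r+p}$ is linear, and the maps $\varphi_r \colon \cN^r \to \overline{\Prism}\{r\}$ carry it to an equivalence $\overline{\Prism}\{r\} \to \overline{\Prism}\{r+p\}$. See \cite[\S 2]{BM23}.

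\item[(S5)] Regular noetherian rings are $F$-smooth \cite[Theorem 4.15]{BM23}. For a $p$-torsion-free regular ring $R$, this says that the Nygaard filtration on each $\Prism\{i\}(R)$ is complete, and that the fiber of $\varphi_r \colon \cN^r(R) \to \overline{\Prism}\{r\}(R)$ has Tor-amplitude in degrees $\ge r+2$ over $R/p$ for every $r \in \Z$.

\item[(S6)] If $B$ is a strictly henselian local ring of residue characteristic $p$, then $\Fp(i)(B)$ lies in $\cD^{\le i}$, and its $i$th cohomology group is generated by symbols of units \cite[\S 5]{AMMN22}, \cite[\S\S 1.2, 5]{BM23}.
\end{enumerate}

\begin{definition} The \emph{defect} of a ring $B$ in weight $i$ is
\[\cC_i(B) = \cofib\big(\Fp(i)(B) \to R\Gamma_{\et}(B[1/p], \mu_p^{\otimes i})\big).\]
\end{definition}

The defect is an fpqc sheaf and commutes with filtered colimits. By (S2) and (S3), the cofiber of $v_1^k$ is the same for $\Fp(i)$ and for $\Fp(i)^\wedge$, so that
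\begin{equation}\label{eq:defect} \cC_i \simeq \colim_k \cofib\big(v_1^k \colon \Fp(i)^\wedge \to \Fp(i+k(p-1))^\wedge\big). \end{equation}

\subsection{Functors of cotangent type} Consider the stable $\infty$-category of functors from animated rings to $\cD(\Z)$. We say that a functor is \emph{of cotangent type} if it lies in the thick subcategory generated by the functors $B \mapsto \wedge^a\LL_B/p$ for $a \ge 0$. The next observation goes back to \cite[\S 5]{AMMN22}.

\begin{lemma}\label{lem:cottype} The functors $\Fp(i)^\wedge$ are of cotangent type. \end{lemma}

\begin{proof} Let $i \ge 0$ and choose $r > pi/(p-1)$. Over a $p$-torsion-free quasiregular semiperfectoid ring, (S4) shows that $\varphi_i$ maps $\cN^{\ge s}$ into $\cN^{\ge p(s-i)} \subset \cN^{\ge s+1}$ for all $s \ge r$. Thus $\varphi_i - \can$ is invertible on the Nygaard completion of $\cN^{\ge r}\Prism\{i\}$, and
\[\Fp(i)^\wedge \simeq \fib\big(\cN^{\ge i}\Prism\{i\}/\cN^{\ge r} \to \Prism\{i\}/\cN^{\ge r}\big).\]
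This equivalence extends to polynomial rings by descent, and then to animated rings by sifted colimits. The right-hand side is of cotangent type by (S2). \end{proof}

\section{The replete \v{C}ech nerve}\label{sec:replete}

In this section we extend functors of cotangent type to pre-log rings, and we record the properties that they inherit from the log cotangent complex.

\subsection{The log cotangent complex} A monoid $M$ is \emph{admissible} if it is saturated and $M^{\gp}$ is torsion-free. It is \emph{toric} if it is also finitely generated. A \emph{pre-log ring} $(A,M)$ is an animated ring $A$ with a map $\Z[M] \to A$. Gabber's log cotangent complex $\LL_{(A,M)}$ \cite[\S 8]{Ols05} is the pushout of
\[\LL_A \leftarrow A \otimes_{\Z[M]} \LL_{\Z[M]} \to A \otimes_\Z M^{\gp}.\]
The right-hand map is an equivalence if $M$ is a group. If $M \to P$ is injective on group completions and $C = A \otimes_{\Z[M]} \Z[P]$, the definition gives a cofiber sequence
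\begin{equation}\label{eq:transitivity} C \otimes_A \LL_{(A,M)} \to \LL_{(C,P)} \to C \otimes_\Z P^{\gp}/M^{\gp}. \end{equation}

\begin{construction}\label{con:nerve} Let $M$ be admissible, and put $M' = M[1/p]$ and $G = M'^{\gp}/M^{\gp}$. Let $Q^n$ be the $(n+1)$-fold coproduct of $M'^{\gp}$ under $M^{\gp}$, and form the pullback
\[P^n = M' \times_{M'^{\gp}} Q^n\]
along the sum map. This is the repletion of the multiplication map from the $(n+1)$-fold coproduct of $M'$ under $M$ to $M'$. The $P^n$ form a cosimplicial monoid under $M$. The formula $(x_0, \dots, x_n) \mapsto (\sum x_k, \bar{x}_1, \dots, \bar{x}_n)$ gives the splitting
\[P^n \cong M' \oplus G^n\]
of the replete diagonal; compare \cite[\S\S 2, 8]{Lun21}.

For a pre-log ring $(A,M)$ we put $C^\bullet = A \otimes_{\Z[M]} \Z[P^\bullet]$. By the splitting, $C^\bullet$ is the cobar construction of the $G$-graded ring $C^0$. In other words, $\Spec C^\bullet$ is the \v{C}ech nerve of $\Spec C^0 \to [\Spec C^0/D(G)]$. For a functor $E$ on rings we define
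\[E(A,M) = \Tot E(C^\bullet).\]
\end{construction}

The following is a form of saturated descent \cite{BLMP23}. We include a proof, as we need it for arbitrary animated rings.

\begin{proposition}\label{prop:descent} Let $(A,M)$ be a pre-log ring with $M$ admissible. The maps $\wedge^a\LL_{C^n}/p \to \wedge^a\LL_{(C^n,P^n)}/p$ are equivalences, and so is
\[\wedge^a\LL_{(A,M)}/p \to \Tot \wedge^a\LL_{(C^\bullet,P^\bullet)}/p.\]
\end{proposition}

\begin{proof} For the first claim it suffices to show that $\LL_{\Z[P]} \to \Z[P] \otimes_\Z P^{\gp}$ is an equivalence modulo $p$ for $P = M' \oplus G^n$. We may treat the two summands separately. The summand $G^n$ is a group. For $M'$ both sides vanish modulo $p$, since $\Fp[M']$ is perfect and $M'^{\gp}$ is uniquely $p$-divisible.

For the second claim, note that $Q^n/M^{\gp} = G^{\oplus [n]}$. By \eqref{eq:transitivity}, the cosimplicial object $\wedge^a\LL_{(C^\bullet,P^\bullet)}/p$ has a finite filtration with graded pieces
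\[\wedge^{a-c}\LL_{(A,M)}/p \otimes_A C^\bullet \otimes_\Z \wedge^c(G^{\oplus [\bullet]}), \qquad 0 \le c \le a.\]
The identity of $G^{\oplus[\bullet]}$ is cosimplicially homotopic to zero: to $f \colon [n] \to [1]$, assign the projection onto the summands indexed by $f^{-1}(0)$. Such a homotopy survives applying $\wedge^c$ and tensoring with another cosimplicial object. Hence the pieces with $c \ge 1$ have trivial totalization.

The piece with $c=0$ is the cobar construction of the $G$-graded module $N = \wedge^a\LL_{(A,M)}/p \otimes_A C^0$. As a comodule, $N$ is a retract of the cofree comodule $N \otimes \Z[G]$, whose cobar construction is split. The totalization is therefore the degree zero part of $N$. This is $\wedge^a\LL_{(A,M)}/p$, because $M' \cap M^{\gp} = M$. \end{proof}

\begin{remark}\label{rem:logthh} The Nygaard graded pieces of the log prismatic cohomology of \cite{BLPO23b} are finite extensions of shifted exterior powers of $\LL_{(A,M)}$. Proposition \ref{prop:descent} thus identifies $\Fp(i)^\wedge(A,M)$ with the log syntomic complex defined there by means of log ${\rm THH}$; see \cite{BLMP23}. The proofs below do not use this identification. \end{remark}

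\subsection{Varying the monoid} Let $M$ be toric, and let $\Sigma$ be a finite fan subdividing the cone dual to $M$. For $\sigma \in \Sigma$, put $M_\sigma = \sigma^\vee \cap M^{\gp}$ and $A_\sigma = A \otimes_{\Z[M]} \Z[M_\sigma]$.

\begin{corollary}\label{cor:vary} Let $E$ be of cotangent type, and let $M$ be admissible.
\begin{enumerate}
\item The functor $(A,M) \mapsto E(A,M)$ commutes with filtered colimits. If $M_\bullet \to M$ is the standard simplicial resolution by free monoids, then $|E(A,M_\bullet)| \simeq E(A,M)$.
\item For a pre-log ring $(A, M \oplus \Z^b)$, we have $E(A,M) \simeq E(A, M \oplus \Z^b)$. If $M$ maps to the units of $A$, then $E(A) \simeq E(A,M)$.
\item If $M$ is toric and $\Sigma$ is as above, then $E(A,M) \simeq \lim_{\sigma \in \Sigma} E(A_\sigma, M_\sigma)$.
\end{enumerate}
\end{corollary}

\begin{proof} In each case, the functors $E$ for which the natural map is an equivalence form a thick subcategory. By Proposition \ref{prop:descent}, we may therefore replace $E(A,M)$ by $\wedge^a\LL_{(A,M)}/p$. Parts (1) and (2) now follow from the definition of $\LL_{(A,M)}$, since $\Z[M_\bullet] \to \Z[M]$ and $M_\bullet^{\gp} \to M^{\gp}$ are weak equivalences.

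For (3), we have $M_\sigma^{\gp} = M^{\gp}$. Hence \eqref{eq:transitivity} gives $\wedge^a\LL_{(A_\sigma,M_\sigma)} \simeq \wedge^a\LL_{(A,M)} \otimes_{\Z[M]} \Z[M_\sigma]$. The finite derived limit of the rings $\Z[M_\sigma]$ is the cohomology of the structure sheaf of the toric scheme of $\Sigma$. This is $\Z[M]$ by \cite[Chapter I, \S 3]{KKMS73} and \cite[Theorem 11.3]{Kat94}. \end{proof}

\section{Residues and symbols}\label{sec:symbols}

The goal of this section is a logarithmic version of (S6). For free monoids it follows from a residue sequence. Such sequences appear in \cite{BLPO23a, BLMP23, RSS26}; we need one for animated rings, together with its effect on symbols.

\subsection{Symbols} An element $m \in M$ defines a character $D(G) \to \mu_{p^n}$ through $m/p^n \in G$. Pushing out the torsor $\Spec C^0 \to [\Spec C^0/D(G)]$ along this character gives a class $\{m\}$ in the first syntomic cohomology group of weight one. It is natural in $(A,M)$. Where $M$ is invertible, it is the Kummer class of $m$ up to a sign that will not matter. A \emph{symbol} is a product of such classes and of Kummer classes of units of $A$.

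\subsection{The residue sequence} Let $M = \N$ with generator $t$, so that $G = \Z[1/p]/\Z$. The projection $P^\bullet \to \N[1/p]$ grades $\Z[P^\bullet]$ by \emph{weight}. Its part of weight zero is $\Z[G^\bullet]$, which is both a subring and a quotient. The class $\{t\}$ is the image of a class $u \in H^1(\Tot \Fp(1)^\wedge(\Z[G^\bullet]))$ under the inclusion. For a functor $E$ we put
\[\overline{E}(B) = \cofib\big(E(B) \to \Tot E(B[G^\bullet])\big).\]

\begin{lemma}\label{lem:gerbe} Let $E$ be of cotangent type.
\begin{enumerate}
\item For an animated $\Z[t]$-algebra $A$, the quotient map $C^\bullet \to (A/t)[G^\bullet]$ induces an equivalence $\cofib(E(A) \to E(A,\N)) \simeq \overline{E}(A/t)$.
\item For an animated ring $B$, the map $\Tot E(B[G^\bullet]) \to E(B[t^{\pm 1}], \N) \simeq E(B[t^{\pm 1}])$ induces an equivalence
\[\overline{E}(B) \simeq \cofib\big(E(B[t]) \sqcup_{E(B)} E(B[t^{-1}]) \to E(B[t^{\pm 1}])\big).\]
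\end{enumerate}
\end{lemma}

\begin{proof} We may assume that $E = \wedge^a\LL/p$. For $A = B[t]$, the equivalences of Proposition \ref{prop:descent} respect weights. They identify $\Tot E(B[G^\bullet])$ with the weight zero part of
\[E(B[t],\N) \simeq \big(\wedge^a\LL_B/p \otimes \Z[t]\big) \oplus \big(\wedge^{a-1}\LL_B/p \otimes \Z[t]\,\dlog t\big),\]
where $\dlog t$ has weight zero. Thus $\overline{E}(B) \simeq \wedge^{a-1}\LL_B/p \cdot \dlog t$. This is also the cofiber in (2), which proves that part.

It follows too that both sides of (1) commute with sifted colimits in $A$, so we may take $A = B[t]$. Then $E(B[t]) \to E(B[t],\N)$ is an equivalence in positive weights, and the quotient map induces the projection onto weight zero. This proves (1). \end{proof}

\begin{proposition}\label{prop:residue} Let $(A, M \oplus \N)$ be a pre-log ring with $M$ admissible. There is a cofiber sequence
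\[\Fp(i)^\wedge(A,M) \to \Fp(i)^\wedge(A, M \oplus \N) \xrightarrow{\rm res} \Fp(i-1)^\wedge(A/t, M)[-1].\]
For a class $x$ of $\Fp(i-1)^\wedge(A,M)$, the residue of $x \cdot \{t\}$ is the restriction of $x$. \end{proposition}

\begin{proof} Let $E = \Fp(i)^\wedge$, which is of cotangent type by Lemma \ref{lem:cottype}. By Mayer--Vietoris, the cofiber in Lemma \ref{lem:gerbe}(2) is $\cofib(E(B) \to E(\mathbb{P}^1_B))[1]$, and the boundary map sends $\{t\}$ to $\pm c_1(\mathcal{O}(1))$. The projective bundle formula therefore shows that multiplication by $u$ is an equivalence
\[\Fp(i-1)^\wedge(B)[-1] \to \overline{E}(B).\]
Together with Lemma \ref{lem:gerbe}(1), this proves the proposition for $M = 0$, naturally in $A$. In general, apply this case to each term of the replete \v{C}ech nerve of $(A,M)$ and totalize. The result is the asserted sequence, because the nerve for $M \oplus \N$ is the diagonal of the bicosimplicial ring so obtained. \end{proof}

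\subsection{Generation by symbols} We can now pass from the trivial monoid to free monoids, and from these to all admissible monoids.

\begin{theorem}\label{thm:connective} Let $(A,M)$ be a pre-log ring with $M$ admissible, such that $\pi_0A$ is strictly henselian local of residue characteristic $p$. Then $\Fp(i)^\wedge(A,M)$ lies in $\cD^{\le i}$, and its $i$th cohomology group is generated by symbols. \end{theorem}

\begin{proof} First let $M = 0$. Write $A = |B_\bullet|$ for a simplicial polynomial ring $B_\bullet$, and let $B_q^h$ be the henselization of $B_q$ at the kernel of its map onto the residue field of $A$. The map $A \to |B_\bullet^h|$ has vanishing cotangent complex. It is an isomorphism on $\pi_0$, since both rings are henselian local and corepresent the same functor on henselian local rings. It is therefore an equivalence. Now (S6) applies to each $B_q^h$. A geometric realization of objects of $\cD^{\le i}$ lies in $\cD^{\le i}$, and its $H^i$ is a quotient of that of the zeroth term. This settles the case $M = 0$.

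Next let $M = \N^r$. We use induction on $r$, for all $A$ and $i$ at once. Let $t$ be the last generator. The ring $A/t$ is either zero or satisfies the hypothesis. So both outer terms in Proposition \ref{prop:residue} lie in $\cD^{\le i}$, and hence so does the middle one. The $i$th cohomology of the third term is generated by symbols of length $i-1$. Each of these lifts to a symbol $x$ on $(A, \N^{r-1})$, since units lift, and is then the residue of the symbol $x \cdot \{t\}$. This completes the induction.

Arbitrary free monoids are filtered colimits of those just treated. The general case follows from Corollary \ref{cor:vary}(1) and the remark on realizations above. \end{proof}

\section{The defect of a regular ring}\label{sec:regular}

There are no log structures in this section. For a $p$-torsion-free regular ring $R$ and a generic point $\eta$ of $\Spec(R/p)$, we write $V_\eta$ for the strict henselization of the discrete valuation ring $R_\eta$.

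\subsection{Detection at generic points} The first assertion below is due to Bhatt--Mathew, and its proof follows their method \cite[\S 5]{BM23}. We go through the argument because the second assertion comes from examining its last step.

\begin{proposition}\label{prop:generic} Let $R$ be a $p$-torsion-free regular noetherian ring, and let $i \ge 0$. Then $\cC_i(R)$ lies in $\cD^{\ge i}$, and the map
\[H^i(\cC_i(R)) \to \prod_\eta H^i(\cC_i(V_\eta))\]
is injective. \end{proposition}

\begin{proof} Put $m = i+p-1$, and let $D_i$ be the cofiber of $v_1 \colon \Fp(i)^\wedge \to \Fp(m)^\wedge$. We prove both assertions with $D_i$ in place of $\cC_i$. This suffices. Indeed, \eqref{eq:defect} then gives $\cC_i(R) \in \cD^{\ge i}$ for all $i$, and the cofiber sequence $D_i \to \cC_i \to \cC_m$ gives $H^i(D_i) \cong H^i(\cC_i)$ on regular rings, as $m > i$.

Consider the following functors, evaluated on $R$:
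\begin{align*}
S &= \cofib\big(v_1 \colon \cN^{\ge i}\Prism\{i\} \to \cN^{\ge m}\Prism\{m\}\big), \\
T^r &= \cofib\big(v_1 \colon \cN^{\ge r-p}\Prism\{i\} \to \cN^{\ge r}\Prism\{m\}\big), \\
K^r &= \cofib\big(\theta \colon \cN^{r-p} \to \cN^r\big) \simeq T^r/T^{r+1}.
\end{align*}
By (S4), the cofiber of $v_1 \colon \Prism\{i\} \to \Prism\{m\}$ is $\overline{\Prism}\{m\}$, so that
\[D_i \simeq \fib\big(\varphi_m - \can \colon S \to \overline{\Prism}\{m\}\big).\]
There is a fiber sequence $T^{m+1} \to S \to \cN^m$, and the two maps factor as
\[\varphi_m \colon S \to \cN^m \to \overline{\Prism}\{m\}, \qquad \can \colon S \to T^m \to \overline{\Prism}\{m\}.\]
These statements are checked on $p$-torsion-free quasiregular semiperfectoid rings, where $S$, $T^r$ and $\overline{\Prism}\{m\}$ are discrete and $\varphi_m$ maps $\cN^{\ge m+1}$ into $I\Prism\{m\}$.

Since $\theta$ is invertible on Hodge--Tate cohomology, $K^r$ is the cofiber of a map $\fib(\varphi_{r-p}) \to \fib(\varphi_r)$, with $\varphi_r$ as in (S5). So $K^r$ has Tor-amplitude in degrees $\ge r-p+1$ over $R/p$. The filtration $T^\bullet$ is complete by (S5), whence $T^r \in \cD^{\ge r-p+1}$. In particular,
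\[T^{m+1} \in \cD^{\ge i+1}, \qquad T^m \in \cD^{\ge i},\]
and $H^i(T^m) \to H^i(K^m)$ is injective.

The fiber of $\varphi_m \colon S \to \overline{\Prism}\{m\}$ is an extension of an object of $\cD^{\ge m+2}$ by $T^{m+1}$, and so lies in $\cD^{\ge i+1}$. Thus $\varphi_m$ is bijective on $H^q$ for $q<i$ and injective on $H^i$. The map $\can$ is zero on $H^q$ for $q<i$, as it factors through $T^m$. We conclude that $D_i(R) \in \cD^{\ge i}$ and that
\[H^i(D_i(R)) = \{x \in H^i(S) : \varphi_m(x) = \can(x)\}.\]
Suppose that such an $x$ maps to zero in $H^i(K^m)$. Then it maps to zero in $H^i(T^m)$. Hence $\varphi_m(x) = \can(x) = 0$, and so $x = 0$. We have found a natural injection
\[H^i(D_i(R)) \hookrightarrow H^i(K^m(R)).\]

It remains to see that $H^i(K^m(R)) \to \prod_\eta H^i(K^m(V_\eta))$ is injective. The filtration in (S2) shows that $K^m$ commutes with ind-\'etale base change. So this map is obtained by tensoring $K^m(R)$ with $R/p \to \prod_\eta V_\eta/p$. The latter is injective, since $R/p$ has no embedded primes. The tensor product of $K^m(R)$ with its cokernel lies in $\cD^{\ge i}$ by the bound on Tor-amplitude, and the claim follows. \end{proof}

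\subsection{The effect of ramification} We use the theorem of Bloch--Kato \cite[Theorem 5.12]{BK86} that $H^i_{\et}(F, \mu_p^{\otimes i})$ is generated by symbols, for every henselian discretely valued field $F$ of characteristic zero and residue characteristic $p$.

\begin{corollary}\label{cor:ramified} Let $R \to R'$ be a flat map of $p$-torsion-free regular noetherian rings. Suppose that its ramification index at every generic point of $\Spec(R'/p)$ is divisible by $p$. Then $H^i(\cC_i(R)) \to H^i(\cC_i(R'))$ is zero. \end{corollary}

\begin{proof} By flatness, a generic point $\eta'$ of $\Spec(R'/p)$ lies over a generic point $\eta$ of $\Spec(R/p)$. The map $R \to V_{\eta'}$ factors through $V_\eta$. By Proposition \ref{prop:generic}, it suffices to show that $H^i(\cC_i(V_\eta)) \to H^i(\cC_i(V_{\eta'}))$ is zero.

By (S6) we have $H^{i+1}(\Fp(i)(V_\eta)) = 0$. So $H^i(\cC_i(V_\eta))$ is a quotient of $H^i_{\et}(V_\eta[1/p], \mu_p^{\otimes i})$, and is generated by symbols of elements of $V_\eta[1/p]^\times$. In $V_{\eta'}[1/p]$, each such element is a unit of $V_{\eta'}$ times a $p$th power. The symbols therefore become symbols of units. These come from $H^i(\Fp(i)(V_{\eta'}))$ and vanish in the defect. \end{proof}

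\section{The comparison theorem}\label{sec:comparison}

We obtain Theorem \ref{mainthm} from three propositions. The first deals with the generic fiber, the second with normal crossings divisors, and the third with general toric charts.

\subsection{Log regular rings} A \emph{log regular ring} is a pre-log ring $(A,M)$, with $A$ a noetherian ring and $M$ toric, whose associated log scheme $X$ is log regular. Every log regular log scheme is \'etale locally of this form with $M$ sharp. In that case
\[\sqrt{X} = [\Spec(\pi_0C^0)/D(G)]\]
by \cite[\S 3]{TV18}. The ring $(A,M)$ is vertical if $p$ is invertible in $A[M^{-1}]$.

We use the following results of Kato \cite[\S\S 2, 6, 8]{Kat94}.
\begin{enumerate}
\item[(K1)] For each prime $\mathfrak{p}$ of $A$, the quotient of $A_\mathfrak{p}$ by the ideal generated by the non-invertible elements coming from $M$ is regular.
\item[(K2)] For every ideal $J \subset M$, the groups ${\rm Tor}_q^{\Z[M]}(A, \Z[M]/\Z[J])$ vanish for $q>0$.
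\item[(K3)] A log scheme which is log smooth over a log regular one is log regular.
\item[(K4)] If $M = \N^a$, then $A$ is regular, and at each prime the generators that are not invertible form part of a regular system of parameters.
\end{enumerate}
Statement (K2) is usually given for a chart that is sharp at $\mathfrak{p}$. The general case follows, because the localization of $M$ at $\mathfrak{p}$ is the sum of a sharp toric monoid $\overline{M}$ and a lattice.

\begin{lemma}\label{lem:qsyn} Let $(A,M)$ be a $p$-torsion-free log regular ring. The rings $C^n$ and $A_\sigma$ are discrete and $p$-torsion-free, and the $C^n$ are $p$-quasisyntomic. \end{lemma}

\begin{proof} By (K2), $A \otimes_{\Z[M]} \Z[J]$ is an ideal of $A$ for every ideal $J$ of $M$. Any $M$-stable subset of $M^{\gp}$ is a filtered union of translates of ideals. As $M$-sets, $M_\sigma$ is such a subset and $P^n$ is a disjoint union of such subsets. This proves the first claim.

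By Proposition \ref{prop:descent} and \eqref{eq:transitivity}, the complex $\LL_{C^n}/p$ is an extension of a free $C^n/p$-module in degree $-1$ by $C^n/p \otimes_A \LL_{(A,M)}$. It therefore suffices to show that $\LL_{(A,M)}$ has Tor-amplitude in $[-1,0]$. As $A$ is noetherian, this can be tested on residue fields. We may thus assume that $A$ is local and replace $M$ by $\overline{M}$. Then $\LL_{(A,M)}$ is an extension of $\LL_{A/\Z[M]}$ by the free module $A \otimes M^{\gp}$. By (K1) and (K2), $\overline{A} = A \otimes_{\Z[M]} \Z$ is a regular ring. Hence $\LL_{A/\Z[M]} \otimes_A \overline{A} \simeq \LL_{\overline{A}}$ has Tor-amplitude in $[-1,0]$. \end{proof}

For a sharp chart, flat descent now gives $R\Gamma(X, \Z/p^n(i)_X) \simeq \Z/p^n(i)(A,M)$. By the lemma and (S1), the syntomic complexes of the rings $C^q$ are uniformly bounded below, so their totalizations commute with filtered colimits. This has two consequences. First, the stalks of $\Z/p^n(i)_X$ are its values on the strict henselizations. Second, \eqref{eq:defect} shows that
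\begin{equation}\label{eq:logdefect} \cC_i(A,M) \simeq \colim_k E_k(A,M) \end{equation}
for every $p$-torsion-free log regular ring, where $E_k = \cofib(v_1^k)$ is of cotangent type.

\subsection{The generic fiber} We need the logarithmic purity theorem of Fujiwara--Kato \cite[\S 7]{Ill02}. It states that if $p$ is invertible on a log regular log scheme, then products of Kummer classes give isomorphisms
\[\wedge^q\big(\mathcal{M}^{\gp}/\mathcal{O}^\times \otimes \Z/p^n(-1)\big) \cong R^qj_*\Z/p^n.\]

\begin{proposition}\label{prop:genericfiber} The map $\alpha$ is an equivalence on $X[1/p]$. Consequently, if $X$ comes from a $p$-torsion-free log regular ring $(A,M)$ with $M$ sharp, then the cofiber of $\alpha$ on global sections is $\cC_i(A,M)$ for $n=1$. \end{proposition}

\begin{proof} We check the first claim on stalks. Let $A$ be strictly henselian with $p$ invertible, and choose $M$ so that its nonzero elements map to the maximal ideal. Then $C^0$ is local and integral over $A$, hence strictly henselian. The group scheme $D(G)$ is the profinite group $\Gamma = {\rm Hom}(M^{\gp}, \Z_p(1))$. It follows that $\Tot R\Gamma_{\et}(C^\bullet, \Z/p^n)$ is the continuous cohomology of $\Gamma$. This is the exterior algebra on $M^{\gp} \otimes \Z/p^n(-1)$, and restriction to $U$ sends its generators to Kummer classes. So $\alpha$ is an equivalence by purity.

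On global sections, $\alpha$ factors as
\[\Fp(i)(A,M) \to \Tot R\Gamma_{\et}(C^\bullet[1/p], \mu_p^{\otimes i}) \to R\Gamma_{\et}(U, \mu_p^{\otimes i}).\]
The second map is an equivalence by the first claim, and the cofiber of the first map is $\cC_i(A,M)$. \end{proof}

\subsection{Normal crossings divisors} The rings $C^n$ are not filtered colimits of regular rings in any evident way. For a free chart we remedy this by presenting the root stack as a quotient by a limit of tori.

\begin{proposition}\label{prop:snc} Let $(A, \N^a)$ be a $p$-torsion-free log regular ring. Then $\cC_i(A,\N^a)$ lies in $\cD^{\ge i}$. If $(A,\N^a)$ is vertical, then it lies in $\cD^{\ge i+1}$. \end{proposition}

\begin{proof} Let $t_1, \dots, t_a \in A$ be the images of the generators. For $m \ge 0$, put
\[R_m = A[u_1^{\pm 1}, \dots, u_a^{\pm 1}, s_1, \dots, s_a]/(s_k^{p^m}u_k - t_k \; : \; 1 \le k \le a).\]
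We grade this ring by $\Gamma_m = p^{-m}\Z^a$, placing $s_k$ in degree $p^{-m}e_k$ and $u_k$ in degree $-e_k$. Let $R_m^n = R_m[\Gamma_m^n]$ be the terms of its cobar construction. Sending $s_k$ to $s_k^p$ gives finite free maps $R_m^n \to R_{m+1}^n$, compatible with the cosimplicial structure. We write $R_\infty^n$ and $\Gamma_\infty$ for the colimits.

The $u_k$ define a $D(\Gamma_\infty)$-equivariant map from $\Spec R_\infty$ to $\mathbb{G}_m^a$. The action on $\mathbb{G}_m^a$ is transitive for the fpqc topology, with stabilizer $D(G)$, and the fiber over the identity is $\Spec C^0$. Therefore
\[[\Spec R_\infty/D(\Gamma_\infty)] \simeq [\Spec C^0/D(G)],\]
and flat descent gives
\[\cC_i(A,\N^a) \simeq \Tot \cC_i(R_\infty^\bullet), \qquad \cC_i(R_\infty^n) \simeq \colim_m \cC_i(R_m^n).\]

The rings $R_m^n$ are $p$-torsion-free, since they are flat over $A$. They are also regular. To see this, localize at a prime of $A$. If $t_k$ is a unit, then adjoining $s_k$ and $u_k$ amounts to adjoining an invertible variable $s_k$. For the remaining $k$, the elements $t_k/u_k$ are part of a regular system of parameters by (K4). Extracting their roots preserves regularity, and the roots $s_k$ are again part of a regular system of parameters. Proposition \ref{prop:generic} now shows that each $\cC_i(R_\infty^n)$ lies in $\cD^{\ge i}$, and hence so does the totalization.

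Suppose that $(A,\N^a)$ is vertical. Then every generic point of $\Spec(R_m^n/p)$ contains some $t_k$, and hence $s_k$. By the previous paragraph, $s_k$ is a uniformizer there. It becomes a $p$th power in $R_{m+1}^n$, so Corollary \ref{cor:ramified} applies to $R_m^n \to R_{m+1}^n$. Thus $H^i(\cC_i(R_\infty^n)) = 0$ for all $n$, and the totalization lies in $\cD^{\ge i+1}$. \end{proof}

\subsection{Toric charts} Lower bounds are preserved by limits, so we may now resolve the singularities of the monoid.

\begin{proposition}\label{prop:toric} Let $(A,M)$ be a $p$-torsion-free log regular ring. Then $\cC_i(A,M)$ lies in $\cD^{\ge i}$. If $(A,M)$ is vertical, then it lies in $\cD^{\ge i+1}$. \end{proposition}

\begin{proof} Choose a subdivision $\Sigma$ of the dual cone of $M$ into regular cones \cite[Chapter I, \S 2]{KKMS73}. Each $M_\sigma$ is then of the form $\N^a \oplus \Z^b$. By (K3) and Lemma \ref{lem:qsyn}, the $(A_\sigma, M_\sigma)$ are $p$-torsion-free log regular rings. They are vertical if $(A,M)$ is, because $A_\sigma[M_\sigma^{-1}] = A[M^{-1}]$.

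Finite limits commute with the colimit in \eqref{eq:logdefect}. Parts (2) and (3) of Corollary \ref{cor:vary} therefore give
\[\cC_i(A,M) \simeq \lim_{\sigma \in \Sigma} \cC_i(A_\sigma, M_\sigma), \qquad \cC_i(A_\sigma, M_\sigma) \simeq \cC_i(A_\sigma, \N^a).\]
The result follows from Proposition \ref{prop:snc}. \end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}] The cofiber of $\alpha$ modulo $p^n$ is an iterated extension of copies of the cofiber modulo $p$. Propositions \ref{prop:genericfiber} and \ref{prop:toric} thus prove (1) and the first assertion of (3).

For (2), let $A$ be the strict henselization of $X$ at a point of $Y$, with a sharp toric chart $M$. The rings $C^q$ are integral over $A$, and hence $p$-henselian. By (S2), the stalk of $\Fp(i)_X$ is $\Fp(i)^\wedge(A,M)$. Theorem \ref{thm:connective} shows that it lies in $\cD^{\le i}$ and that its top cohomology is generated by symbols.

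By d\'evissage, the stalk of $\Z/p^n(i)_X$ lies in $\cD^{\le i}$ as well. If $H_n$ denotes its $i$th cohomology group, the long exact sequences then give $H_n/pH_n \cong H_1$. Symbols lift to $H_n$, and $p^nH_n = 0$, so they generate $H_n$. The stalk of $\mathcal{M}^{\gp}$ is generated by $M$ and $A^\times$. Hence $\alpha(H_n)$ is the subgroup generated by the symbols of sections of $\mathcal{M}^{\gp}$. Since $\alpha$ is injective on $H_n$ by (1), this proves (2).

Finally, let $X$ be vertical. Then $\alpha$ is an isomorphism on cohomology sheaves in degrees $\le i$, and $\iota^*\Z/p^n(i)_X$ has no cohomology in higher degrees. This is the equivalence in (3). \end{proof}

\end{document}
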